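\documentclass[12pt,a4paper,oneside]{amsart}
\usepackage{amsfonts, amsmath, amssymb, amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\conv}{conv}

\title{A Sharp $(p,q)$-Theorem for Line Transversals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a finite family of convex sets in $\R^d$ such that among any $p$ members some $q$ have a common point. We show that if $q>d/2$, then $F$ can be pierced by a number of lines that depends only on $p$ and $d$. The range of $q$ is optimal in every dimension $d\geq 2$, even if we only ask for a line through a positive fraction of a $q$-wise intersecting family. This answers a question of B\'ar\'any and Kalai in the case of lines. The same method shows that among more than $2d/3$ families with the colorful intersection property, one can be pierced by a bounded number of lines.
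\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
All families in this paper are finite and consist of nonempty sets. A family has the {\em $(p,q)$-property} if among any $p$ of its members there are $q$ with a common point. It is {\em $q$-wise intersecting} if any $q$ or fewer members have a common point. A collection of points or lines {\em pierces} a family if every member meets at least one of them.

Alon and Kleitman \cite{AK} proved the conjecture of Hadwiger and Debrunner \cite{HD} that, for $p\geq q\geq d+1$, every family of convex sets in $\R^d$ with the $(p,q)$-property can be pierced by a bounded number of points. For $q\leq d$ this fails, and the next thing to ask for is a bounded number of lines. When $q=d$ they are obtained by projecting to $\R^{d-1}$. For smaller $q$ the two main ingredients of the Alon--Kleitman method are missing: in dimension three and higher, lines admit neither a fractional Helly theorem \cite{AKMM} nor weak $\eps$-nets \cite{CGH}.

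\medskip

Families $F_1,\dots,F_m$ have the {\em colorful intersection property} if any $m$ sets, one from each family, have a common point. What this implies for $m\leq d$ was studied by Montejano and Karasev \cite{MK}, by Mart\'inez-Sandoval, Rold\'an-Pensado and Rubin \cite{MRR}, and by Dobbins, Holmsen and Lee \cite{DHL}. A special case of \cite[Corollary 1.5]{DHL} says that if $m>d/2$ and each family consists of three convex sets in $\R^d$, then some family has a line transversal.

\medskip

For large families much less is in the literature. B\'ar\'any and Kalai \cite[Section 8.1]{BK} posed the general problem: {\em For which $d$, $q$ and $k$ does every $q$-wise intersecting family of convex sets in $\R^d$ have a $k$-flat that meets a positive fraction of its members?} Most of the attention has gone to $(d,q,k)=(3,2,1)$ and its two-colored version. Special classes of sets were treated in \cite{Bar, BDPV}, and Rubin \cite{Rub} recently proved that the answer for $(3,2,1)$ is positive.

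\subsection{Main results}
We determine, in every dimension, the values of $q$ for which there is a $(p,q)$-theorem for lines.

\begin{theorem}\label{thm:pq}
For all integers $p\geq q>d/2$ there is a constant $c=c(p,d)$ such that every family of convex sets in $\R^d$ with the $(p,q)$-property can be pierced by $c$ lines.
\end{theorem}

\begin{remark}\label{rem:sharp}
The condition $q>d/2$ cannot be weakened. Let $1\leq k\leq d$ and take any number of generic flats of codimension $k$ in $\R^d$. They are $q$-wise intersecting whenever $qk\leq d$. The $(k-1)$-flats form a manifold of dimension $k(d-k+1)$, and meeting a given $(k-1)$-flat imposes one condition on a flat of codimension $k$. So no $(k-1)$-flat meets more than $k(d-k+1)$ members. For $k=2$ we get arbitrarily large $\lfloor d/2\rfloor$-wise intersecting families in which no line meets more than $2d-2$ members.
\end{remark}

The proof also gives a colorful statement.

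\begin{theorem}\label{thm:colorful}
For every $d$ there is a constant $c'=c'(d)$ with the following property. If $m>2d/3$ and $F_1,\dots,F_m$ are families of convex sets in $\R^d$ with the colorful intersection property, then one of them can be pierced by $c'$ lines.
\end{theorem}

\begin{remark}
Unlike Theorem \ref{thm:pq}, Theorem \ref{thm:colorful} is not claimed to be optimal. Remark \ref{rem:sharp} shows that $m>d/2$ is necessary, and our argument does not cover $d/2<m\leq 2d/3$. The constants in both theorems come from repeated use of Ramsey's theorem, and we do not estimate them.
\end{remark}

\subsection{An application to the problem of B\'ar\'any and Kalai}
Let $k(d,q)$ be the least $k$ for which their question has a positive answer.

\begin{corollary}
We have $\lfloor d/q\rfloor\leq k(d,q)\leq\max\{1,d-2q+2\}$, and $k(d,q)=\lfloor d/q\rfloor$ whenever $d\leq 2q$. In particular, for $d\geq2$ a line through a positive fraction is guaranteed if and only if $q>d/2$.
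\end{corollary}

\begin{proof}
The lower bound is Remark \ref{rem:sharp}. For $d<2q$ the upper bound is Theorem \ref{thm:pq} with $p=q$. For $d\geq 2q$, project to $\R^{2q-1}$ and take preimages of the piercing lines. The two bounds agree for $q\leq d\leq 2q$, and for $d<q$ Helly's theorem gives $k(d,q)=0$.
\end{proof}

\begin{remark}
We choose a point in each nonempty $q$-wise intersection and show that, on a large subfamily and in suitable coordinates, these points are governed by a binary decision tree with at most $d$ nodes. A counting argument shows that such a tree needs $2q$ nodes to obstruct our construction of a line.

Extracting rapidly growing coordinates by Ramsey's theorem is a known technique for sequences of numbers and of vectors \cite{BM, BLN, Por}, and Lemma \ref{lem:steep} extends it to points indexed by tuples. Lemma \ref{lem:lead} is a form of the classical fact that canonical orderings are lexicographic (compare \cite{FG}). Our last step follows the scheme of \cite{AK, Mat}, with a fixed point theorem in place of linear programming duality.
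\end{remark}

\section{Proof of Theorems \ref{thm:pq} and \ref{thm:colorful}}

We will find inside each convex set a polytope with few vertices, and pierce these polytopes. Incidence between lines and polytopes with at most $v$ vertices is a semialgebraic relation of bounded complexity, so its primal and dual shatter functions are polynomially bounded. The fractional Helly theorem for such set systems and the $\eps$-net theorem therefore give the following. Here all distributions have finite support, and a polytope may be empty.

\begin{theorem*}[Matou\v{s}ek \cite{Mat}; Haussler and Welzl \cite{HW}]
For all $d$ and $v$ there is an integer $n$ such that the following holds for polytopes in $\R^d$ with at most $v$ vertices.
\begin{enumerate}
\item[(a)] For every $\gamma>0$ there is a $\delta>0$ such that if $n$ independent copies of a random polytope $P$ have a line transversal with probability at least $\gamma$, then some line meets $P$ with probability at least $\delta$.
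\item[(b)] For every $\delta>0$ there is a $c$ such that, for every random line, the polytopes which it meets with probability at least $\delta$ can be pierced by $c$ lines.
\end{enumerate}
\end{theorem*}

For $I\subset\mathbb N$ we write the elements of $\binom Iq$ as increasing tuples $T=(t_1,\dots,t_q)$, and call $t_j$ the entry in {\em position} $j$. The core of the proof is a statement about arbitrary points indexed by such tuples.

\begin{proposition}\label{prop:main}
Let $d<2q$ and $s=2q(d+1)$. For every $n$ there is an $N$ with the following property. For every map $x:\binom{[N]}q\to\R^d$ there are pairwise disjoint $(s+1)$-sets $S_1,\dots,S_n\subset[N]$, elements $\alpha_k\in S_k$, and a line that meets each of the polytopes
\[\conv\{x(T) : \alpha_k\in T\subset S_k\},\qquad 1\leq k\leq n.\]
If $d<3q/2$, there is a position $i$, independent of $k$, such that only the tuples with $t_i=\alpha_k$ are needed.
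\end{proposition}

\subsection{Steep coordinates}
Let $M>1$. A positive function $\phi$ on $\binom Iq$ is {\em $M$-increasing at position $j$} if
\[t_j<t'_j\implies\phi(T')\geq M\phi(T),\]
whatever the other entries of $T$ and $T'$ are. A function $\phi$ is {\em $M$-steep} if it has a constant nonzero sign and one of $|\phi|$ and $1/|\phi|$ is $M$-increasing at some position. Positive functions $f_1,\dots,f_r$ form an {\em $M$-steep system} if $f_b/f_a$ is $M$-steep for all $a\neq b$.

\begin{lemma}\label{lem:steep}
For all $q,D,K$ and $M>1$ there is an $N$ with the following property. For any real functions $\phi_1,\dots,\phi_D$ on $\binom{[N]}q$ there are a $K$-set $I\subset[N]$ and an $M$-steep system $f_1,\dots,f_r$ on $\binom Iq$, with $r\leq D$, whose linear span contains the restrictions of $\phi_1,\dots,\phi_D$.
\end{lemma}

The proof is postponed to Section \ref{sec:steep}. It uses the next subsection, which does not depend on the lemma.

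\subsection{The decision tree}
We use rooted binary trees, and {\em node} always means internal node, so a tree with $r$ leaves has $r-1$ nodes. A node $\mu$ has a left subtree $L(\mu)$ and a right subtree $R(\mu)$. Leaves and nodes are ordered from left to right, with $\mu$ between $L(\mu)$ and $R(\mu)$.

\begin{lemma}\label{lem:tree}
Let $f_1,\dots,f_r$ be an $M$-steep system on $\binom Iq$, where $|I|\geq q(r+2)$. There is a binary tree with leaf set $[r]$, and a label $\pi(\mu)\in[q]$ for each node, such that $f_b/f_a$ is $M$-increasing at position $\pi(\mu)$ for all leaves $a\in L(\mu)$ and $b\in R(\mu)$.
\end{lemma}

\begin{proof}
By induction it suffices to construct the root, for $r\geq2$. Choose $q$ successive groups of $r+2$ elements of $I$. Let the $j$th group have least element $b_j^-$, greatest element $b_j^+$, and remaining elements $B_j$. For a function $h$ on $\binom Iq$, let $\delta_jh$ be the change in $h$ when $t_j$ moves from $b_j^-$ to $b_j^+$, averaged over all choices of $t_l\in B_l$ for $l\neq j$.

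Let $h=\log(f_b/f_a)$, where $f_b/f_a$ is $M$-increasing at position $l$. Then $\delta_lh>0$, and we claim that
\begin{equation}\label{eq:speed}
\delta_lh\geq r\,|\delta_jh|\qquad\text{for } j\neq l.
\end{equation}
Fix the entries outside positions $j$ and $l$. For each of the $r$ values $t_l\in B_l$, the two values of $h$ at $t_j=b_j^\pm$ span an interval. These intervals are disjoint, and for any $t_j\in B_j$ they all lie between the values of $h$ at $t_l=b_l^-$ and at $t_l=b_l^+$. Averaging gives \eqref{eq:speed}.

Now choose $j$ so that the $r$ numbers $\delta_j\log f_a$ have the largest spread $\Delta>0$. Split them at their largest gap, putting the smaller ones on the left. For $a$ on the left and $b$ on the right we have $\delta_j\log(f_b/f_a)\geq\Delta/(r-1)$. If $f_b/f_a$ or its inverse were $M$-increasing at a position $l\neq j$, then by \eqref{eq:speed} the spread for $l$ would exceed $\Delta$. So $f_b/f_a$ is $M$-increasing at position $j$.
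\end{proof}

From now on we number the leaves from left to right. Put $\eps=M^{-1/2}$ and $f(T)=(f_1(T),\dots,f_r(T))$. For a nonzero vector $u\in\R^r_{\geq0}$ define
\[\|T\|_u=\max\{f_a(T)/u_a : u_a>0\}.\]
Suppose $u$ is supported on $L(\mu)$ and $u'$ on $R(\mu)$. Then $\|T\|_{u'}/\|T\|_u$ is $M$-increasing at position $\pi(\mu)$. To compare $T$ with a tuple $T'$ whose entry in this position is larger, use the leaf $b$ that attains $\|T\|_{u'}$ and the leaf $a$ that attains $\|T'\|_u$.

Give $\mu$ a {\em threshold} $\tau_\mu\in\R\setminus I$. We say that $T$ {\em goes left} at $\mu$ if $t_{\pi(\mu)}<\tau_\mu$, and {\em goes right} otherwise. By the previous paragraph, for any $u$ and $u'$ supported on opposite sides of $\mu$ there is a number $\sigma=\sigma(u,u')>0$ such that
\begin{equation}\label{eq:join}
\begin{aligned}
\|T\|_{\sigma u'}&\leq\eps\|T\|_u&&\text{if $T$ goes to the side of $u$},\\
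\|T\|_{u}&\leq\eps\|T\|_{\sigma u'}&&\text{if $T$ goes to the side of $u'$}.
\end{aligned}
\end{equation}
Let $G$ be a subtree all of whose nodes have thresholds. Forming $u+\sigma u'$ repeatedly, from the leaves upwards, we obtain a vector $w=w^G$ whose support is the leaf set of $G$ and which has the following property. If $T$ starts at the root of $G$ and arrives at the leaf $a$, then
\begin{equation}\label{eq:window}
f_b(T)/w_b\leq\eps\,f_a(T)/w_a\qquad\text{for every other leaf $b$ of $G$}.
\end{equation}

\subsection{Assigning positions to the leaves}
We want to reach each leaf $a$ by a tuple that contains a prescribed index, and we may choose the position $\rho(a)$ of that index. Call a map $\rho:[r]\to[q]$ {\em compatible} with the node $\mu$ if
\[\rho<\pi(\mu)\text{ on all leaves of }R(\mu),\quad\text{or}\quad\rho>\pi(\mu)\text{ on all leaves of }L(\mu).\]
Call $\rho$ {\em admissible} if it is compatible with every node, or with every node but one. In the second case the {\em exceptional} node $\nu$, with label $i$, is required to satisfy:
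\begin{enumerate}
\item[(A1)] $\rho\geq i$ on the leaves of $L(\nu)$, and $\rho\leq i$ on the leaves of $R(\nu)$;
\item[(A2)] no label other than $i$ occurs in both $L(\nu)$ and $R(\nu)$.
\end{enumerate}

\begin{lemma}\label{lem:positions}
A binary tree with labels in $[q]$ and fewer than $2q$ nodes has an admissible map. If it has fewer than $3q/2$ nodes, then it has a constant admissible map.
\end{lemma}

\begin{proof}
A {\em path} is a sequence of nodes in which any two consecutive terms $\mu,\mu'$ satisfy $\pi(\mu')\leq\pi(\mu)+1$, and $L(\mu)$ and $R(\mu')$ have a common leaf. The nodes of a path move strictly to the left. A path that begins with a label at most $i$ and ends with a label at least $i$ contains a node labelled $i$. A path is {\em complete} if it begins with label $1$ and ends with label $q$. A node is {\em useful} if it lies on a complete path.

Suppose there is no complete path. Let $\rho_0\equiv1$. Call a node {\em reached} if it ends a path whose first node $\mu_1$ satisfies $\rho_0(b)\geq\pi(\mu_1)$ for some leaf $b\in R(\mu_1)$. Define
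\begin{equation}\label{eq:rho}
\rho(a)=\max\big(\{\rho_0(a)\}\cup\{\pi(\mu)+1 : \mu\text{ is reached and }a\in L(\mu)\}\big).
\end{equation}
No node labelled $q$ is reached, so $\rho\leq q$. If $\rho(b)\geq\pi(\mu)$ for some leaf $b\in R(\mu)$, then $\mu$ is reached, and so $\rho>\pi(\mu)$ on $L(\mu)$. Thus $\rho$ is compatible with every node.

We may therefore assume that there is a complete path, so that every label has a useful node. Suppose that the label $i$ has exactly one useful node $\nu=\nu_i$. Let $\rho_0$ equal $i$ on $L(\nu)$ and $1$ elsewhere, and define $\rho$ by \eqref{eq:rho}, now using only paths that avoid $\nu$. As before, $\rho$ is compatible with all nodes other than $\nu$.

Every path used in this definition begins with a label at most $i$. It either begins with label $1$, or it can be preceded by the part of a complete path that ends at $\nu$. If it ends with a label at least $i$, then it contains a node labelled $i$ other than $\nu$, and hence is not part of a complete path. Therefore it cannot end with label $q$. Nor can it end at a node $\mu$ with $\pi(\mu)\geq i$ such that $L(\mu)$ and $R(\nu)$ share a leaf, for then we could continue it to $\nu$ and on to label $q$. This shows that $\rho\leq q$ and that (A1) holds. If (A2) holds as well, then $\rho$ is admissible.

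So assume that (A2) fails at every such $\nu_i$, and choose a label $j=j(i)\neq i$ that occurs on both sides of $\nu_i$. Every complete path contains $\nu_i$ and no other node labelled $i$. Hence the useful nodes in $L(\nu_i)$, which come after $\nu_i$ on their paths, have labels greater than $i$. Likewise the useful nodes in $R(\nu_i)$ have labels less than $i$. Assign to $i$
\[\begin{array}{ll}
\text{the rightmost node labelled $j$ in $L(\nu_i)$}&\text{if } j<i,\\
\text{the leftmost node labelled $j$ in $R(\nu_i)$}&\text{if } j>i.
\end{array}\]
The assigned node is not useful.

We check that the assignment is injective. Suppose a node $\mu$ labelled $j$ is assigned to both $i$ and $i'$, where $\nu_{i'}$ lies below $\nu_i$. Say $j<i$, the other case being symmetric. Then $\nu_{i'}$ is a useful node of $L(\nu_i)$, so $i'>i>j$, and therefore $\mu\in L(\nu_{i'})$. But $R(\nu_{i'})\subset L(\nu_i)$ also contains a node labelled $j$, so $\mu$ is not the rightmost one in $L(\nu_i)$. This is a contradiction. Each label thus accounts for two useful nodes, or for one useful node and its assigned node. So the tree has at least $2q$ nodes, which proves the first statement.

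For the second statement, let $n_j$ be the number of nodes labelled $j$. The constant map $i$ is admissible if $n_i=0$, or if $n_i=1$ and the node labelled $i$ satisfies (A2). Suppose neither happens for any $i$, and let $u$ be the number of labels with $n_i=1$. Clearly $\sum_j(n_j-1)\geq q-u$. A node that has a label $j$ on both sides, different from its own, is the lowest common ancestor of two consecutive nodes labelled $j$. So also $\sum_j(n_j-1)\geq u$, and the tree has at least $3q/2$ nodes.
\end{proof}

\subsection{The transversal line}
We now prove Proposition \ref{prop:main}. Let $M$ be large in terms of $d$ and $q$. Apply Lemma \ref{lem:steep} to the $d+1$ coordinates of $(x(T),1)$, with $K=2^dn(s+1)$. We obtain a set $I$, an $M$-steep system with $r\leq d+1$ members, and a linear map $\Psi:\R^r\to\R^{d+1}$ such that $\Psi(f(T))=(x(T),1)$. The tree of Lemma \ref{lem:tree} has at most $d$ nodes. By Lemma \ref{lem:positions} it has an admissible map $\rho$, which we take to be constant if $d<3q/2$.

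Divide $I$ into $s+1$ successive blocks of equal size. Call the middle block $J$, and group the others into zones of $d+1$ blocks each:
\[Z_1^-<\dots<Z_q^-<J<Z_1^+<\dots<Z_q^+.\]
If $\alpha$ is the $k$th element of $J$, let $S_\alpha$ consist of the $k$th elements of all the blocks. The sets $S_\alpha$ are pairwise disjoint.

\begin{claim*}
There is a list of at most $2^d$ linear subspaces of $\R^r$, each of dimension at most two, with the following property. For every $\alpha\in J$, one of them contains a nontrivial nonnegative combination of vectors $f(T)$ such that $T\subset S_\alpha$ and $T$ has $\alpha$ in a position from the range of $\rho$.
\end{claim*}

Since $|J|=2^dn$, one subspace works for $n$ values of $\alpha$. Its image under $\Psi$ meets $\R^d\times\{1\}$ in a point or a line, so the Claim implies the proposition.

\medskip
\noindent{\em The tuples.} Fix $\alpha$. For a leaf $a$, define $T_a\subset S_\alpha$ as follows. Its entry in position $\rho(a)$ is $\alpha$. Its entry in position $j$ is taken from the $a$th block of $Z_j^-$ if $j<\rho(a)$, and from the $a$th block of $Z_j^+$ if $j>\rho(a)$.

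Let $\mu$ be a non-exceptional node with label $j$, lying between the leaves $l$ and $l+1$. Put its threshold between the blocks $l$ and $l+1$ of $Z_j^+$ if $\rho<j$ on $R(\mu)$, and between those blocks of $Z_j^-$ otherwise. The thresholds do not depend on $\alpha$. In the first case, for $a\in R(\mu)$ the $j$th entry of $T_a$ lies in $Z_j^+$ above the threshold. For $a\in L(\mu)$ it lies in $Z_j^+$ below the threshold, or it is at most $\alpha$. The second case is symmetric, as then $\rho>j$ on $L(\mu)$. So {\em at every non-exceptional ancestor of $a$, the tuple $T_a$ goes towards $a$.}

If there is no exceptional node, let $w$ be the vector from \eqref{eq:window} for the whole tree. After scaling its rows, the matrix $(f_b(T_a)/w_b)_{a,b}$ is entrywise within $\eps$ of the identity. For large $M$ it follows that $w$ is a positive combination of the $f(T_a)$, and the Claim holds with the single subspace $\R w$.

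Now let $\nu$ be exceptional, with label $i$. Write $L=L(\nu)$ and $R=R(\nu)$, and let $L_0\subset L$ and $R_0\subset R$ be the sets of leaves with $\rho=i$. Both are nonempty, by (A1) and the failure of compatibility. For $a\in L_0$ and $b\in R_0$, let $T_{ab}$ agree with $T_a$ in the positions that occur as labels in $L$, and with $T_b$ in all other positions. Its entry in position $i$ is $\alpha$. By (A2), it arrives at $a$ when started at the root of $L$, and at $b$ when started at the root of $R$. At every node above $\nu$ it goes towards $\nu$.

For a subtree $G$ rooted at $\nu$ or at an ancestor of $\nu$, let $Q_G$ consist of all the $T_{ab}$, together with the $T_a$ for the leaves $a$ of $G$ outside $L_0\cup R_0$.

\medskip
\noindent{\em The subspaces.} We climb from $\nu$ to the root, keeping two vectors $u_0,u_1$ whose supports partition the leaves of the current subtree $G$. At $\nu$ we take $u_0=w^L$ and $u_1=w^R$. To pass to the parent of $G$, let $H$ be the other subtree of the parent, and put $\sigma_h=\sigma(u_h,w^H)$ for $h=0,1$. Choose one value of $h$ and replace $u_h$ by $u_h+\sigma_hw^H$. The list in the Claim consists of the spans of the final pairs $u_0,u_1$, over all sequences of choices. It does not depend on $\alpha$.

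\medskip
\noindent{\em The verification.} Suppose that the Claim fails, for some $\alpha$, in a sequence of instances with $M\to\infty$. The number of leaves and the size of each $Q_G$ are bounded. Passing to subsequences, we may assume that all discrete data are constant and that the bounded vectors defined below converge.

At each stage of the climb we will choose scalars $\kappa_0,\kappa_1>0$, put $y=\kappa_0u_0+\kappa_1u_1$, and consider the vectors
\[z_T=\Big(\frac{f_a(T)}{y_a\,\|T\|_y}\Big)_{a\in G},\qquad T\in Q_G,\]
whose entries lie in $[0,1]$. Let $\bar z_T$ be their limits, and let $W$ be the plane of vectors that are constant on the support of $u_0$ and on the support of $u_1$. We maintain the following property.
\begin{enumerate}
\item[$(*)$] The $\bar z_T$ and $W$ together span $\R^G$, and some combination of the $\bar z_T$ with all coefficients positive lies in $W$ and has all entries positive.
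\end{enumerate}

We begin at $\nu$. Let $m(T)=\|T\|_{w^R}/\|T\|_{w^L}$, which is $M$-increasing at position $i$. Put
\[\kappa_0=1,\qquad\kappa_1=\max_{a\in L_0}\,\min_{b\in R_0}\,m(T_{ab}).\]
For a leaf $a\in L\setminus L_0$, the $i$th entry of $T_a$ is less than $\alpha$. Hence $m(T_a)\leq\kappa_1/M$, and by \eqref{eq:window} the limit $\bar z_{T_a}$ is the unit vector $e_a$. In the same way $\bar z_{T_b}=e_b$ for $b\in R\setminus R_0$. Each $\bar z_{T_{ab}}$ is a nonzero nonnegative combination of $e_a$ and $e_b$. The coefficient of $e_a$ is $1$ if $m(T_{ab})\leq\kappa_1$, and that of $e_b$ is $1$ if $m(T_{ab})\geq\kappa_1$. By the choice of $\kappa_1$, every coordinate therefore equals $1$ in some $\bar z_T$.

Let $g\neq0$ be orthogonal to $W$, so that its entries sum to zero on $L$ and on $R$. We find a $T$ with $g\cdot\bar z_T<0$. If $g_a<0$ for a leaf $a$ outside $L_0\cup R_0$, take $T_a$. If $g_a<0$ and $g_b<0$ for some $a\in L_0$ and $b\in R_0$, take $T_{ab}$. In the remaining case $g$ vanishes on one of $L$ and $R$, and is negative at some leaf of the other. Take a $T$ for which the entry of $\bar z_T$ at this leaf is $1$. We conclude that the $\bar z_T$ positively span the quotient by $W$. Since every coordinate is positive in some $\bar z_T$, property $(*)$ holds.

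When passing to the parent, choose $h$ so that $\kappa_h\sigma_h$ is minimal, and keep $\kappa_0$ and $\kappa_1$. Then $y$ is replaced by $y+y'$, where $y'=\kappa_h\sigma_hw^H$. A tuple $T\in Q_G$ goes to the side of $G$, so \eqref{eq:join} gives
\[\|T\|_{y'}\leq\eps\,\|T\|_{\kappa_hu_h}\leq\eps\,\|T\|_y.\]
For a leaf $a$ of $H$, the tuple $T_a$ goes to the side of $H$. So for both $l=0$ and $l=1$ we have
\[\|T_a\|_{\kappa_lu_l}\leq\eps\,\|T_a\|_{\kappa_l\sigma_lw^H}\leq\eps\,\|T_a\|_{y'}.\]
The new limit vectors are thus the old ones, extended by zeros, together with all the unit vectors $e_a$ for $a\in H$. Property $(*)$ is preserved.

At the root, $(*)$ says that modulo $W$ the origin is an interior point of the convex hull of the $\bar z_T$. For large $M$ the same is then true of the $z_T$. This means that a nontrivial nonnegative combination of the $f(T)$ lies in the span of $u_0$ and $u_1$, contrary to our assumption. The Claim and Proposition \ref{prop:main} follow. \qed

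\subsection{Finishing the proof}
Let $F$ be as in Theorem \ref{thm:pq}. For each multiset of $q$ members that have a common point, fix one such point. For $C,C_1,\dots,C_s\in F$, let $P(C;C_1,\dots,C_s)$ be the convex hull of the points fixed for multisets that consist of $C$ and $q-1$ of the terms $C_1,\dots,C_s$. This polytope lies in $C$ and has at most $v=\binom s{q-1}$ vertices. Take $n=n(d,v)$ from the theorem quoted at the start of this section, and $N$ from Proposition \ref{prop:main}.

Any sequence of $pq$ members of $F$ contains $p$ distinct members or $q$ equal ones, so some $q$ of its terms have a common point. By Ramsey's theorem there is an $N'$ such that every sequence of $N'$ members has a $q$-wise intersecting subsequence of length $N$.

Let $\theta$ be any probability distribution on $F$, and sample $N'$ members independently. By Proposition \ref{prop:main} we can always select $n$ disjoint ordered groups of $s+1$ samples whose polytopes have a line transversal. There are at most $(N')^{n(s+1)}$ possible selections, and each fixed selection gives $n$ independent copies of the same random polytope. By part (a) of the quoted theorem there is a $\delta>0$, independent of $F$ and $\theta$, such that
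\begin{equation}\label{eq:delta}
\max_\ell\ \sum_{C\in F}\theta(C)\,\psi(\theta,C,\ell)\geq\delta.
\end{equation}
Here $\psi(\theta,C,\ell)$ is the probability that the line $\ell$ meets $P(C;C_1,\dots,C_s)$ when the $C_l$ are drawn independently from $\theta$. There are only finitely many polytopes, so we may restrict $\ell$ to a finite set $\mathcal L$ that realizes all their intersection patterns with lines.

Let $\lambda$ range over the distributions on $\mathcal L$. Associate to $(\theta,\lambda)$ the set of all pairs $(\theta',\lambda')$ such that
\begin{itemize}
\item $\theta'$ is supported on the sets $C$ that minimize $\sum_\ell\lambda(\ell)\psi(\theta,C,\ell)$, and
\item $\lambda'$ is supported on the lines $\ell$ that maximize $\sum_C\theta(C)\psi(\theta,C,\ell)$.
\end{itemize}
These sets are nonempty and convex, and the correspondence has a closed graph because $\psi$ is continuous in $\theta$. By Kakutani's theorem \cite{Kak} it has a fixed point $(\theta,\lambda)$. At this point \eqref{eq:delta} gives
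\[\min_{C\in F}\sum_\ell\lambda(\ell)\psi(\theta,C,\ell)=\sum_{C,\ell}\theta(C)\lambda(\ell)\psi(\theta,C,\ell)\geq\delta.\]
Hence {\em every} $C\in F$ contains a polytope with at most $v$ vertices that is met by a $\lambda$-random line with probability at least $\delta$. By part (b), a bounded number of lines pierce all these polytopes. As $q\leq p$, the bound depends only on $p$ and $d$. This proves Theorem \ref{thm:pq}. \qed

\medskip

For Theorem \ref{thm:colorful} we may assume that no $F_i$ is empty and, after discarding some families, that $m=\lfloor2d/3\rfloor+1$. Put $q=m$ and fix a point in each colorful intersection. Given distributions $\theta=(\theta_1,\dots,\theta_m)$ on the families, a {\em sample} now consists of one independent random member of each family. For $C\in F_i$ and $s$ samples, let $P_i$ be the convex hull of the points fixed for colorful selections that consist of $C$ and sampled members of the other families. It lies in $C$ and has at most $s^{m-1}$ vertices. Let $\psi_i(\theta,C,\ell)$ be the probability that $\ell$ meets $P_i$.

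Take $N$ samples, and let $x(T)$ be the point fixed for the selection that takes its member of $F_j$ from sample $t_j$, for each $j$. The last sentence of Proposition \ref{prop:main} and part (a) give, as above,
\[\max_\ell\ \sum_{i=1}^m\sum_{C\in F_i}\theta_i(C)\,\psi_i(\theta,C,\ell)\geq\delta.\]
Apply Kakutani's theorem with $\lambda'$ supported on the lines that attain this maximum, and with each $\theta_i'$ supported on the minimizers of $\sum_\ell\lambda(\ell)\psi_i(\theta,C,\ell)$. At a fixed point the $m$ minima add up to at least $\delta$. One of them is at least $\delta/m$, and by part (b) the corresponding family can be pierced by a bounded number of lines. \qed

\section{Proof of Lemma \ref{lem:steep}}\label{sec:steep}

There are two steps. We first treat a single function. We then add functions to a steep system one at a time, correcting each by a combination of the earlier ones that we find by interpolation. A {\em large} set means one whose size can be made arbitrarily large by taking $N$ large enough, independently of the given functions. We pass to a large subset only a bounded number of times.

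\subsection{A single function}

\begin{lemma}\label{lem:lead}
Let $\phi$ be a real function on $\binom{[N]}q$. On the tuples from some large set, either $\phi$ is constant, or there are a position $j$ and a choice of sign such that $t_j<t_j'$ implies $\pm\phi(T)<\pm\phi(T')$.
\end{lemma}

\begin{proof}
By Ramsey's theorem we may assume that the sign of $\phi(T')-\phi(T)$ depends only on the order type of the pair $(T,T')$. The same rule defines a total preorder $\preceq$ on increasing $q$-tuples of real numbers, since transitivity involves at most $3q$ entries.

For $v\in\R^q$ and small $\eta>0$, the order type of $(T,T+\eta v)$ depends only on the signs of the coordinates of $v$. So $P=\{v : T\preceq T+\eta v\}$ is independent of $T$ and invariant under positive diagonal matrices. By transitivity it is a convex cone, and $P\cup-P=\R^q$.

If $P=\R^q$, then any two tuples can be joined by small steps between equivalent tuples, and $\phi$ is constant. Otherwise $P$ lies in a closed halfspace and contains its interior. By invariance this halfspace is $\{\pm v_j\geq0\}$ for some $j$. If $t_j<t'_j$, move from $T$ to $T'$ along a straight segment in small steps. Each step is strictly monotone for $\preceq$ in the same direction.
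\end{proof}

\begin{lemma}\label{lem:single}
Let $\phi$ be a real function on $\binom{[N]}q$ and let $M>1$.
\begin{enumerate}
\item[(i)] On the tuples from some large set, there is a constant $c$ such that $\phi-c$ is identically zero or $M$-steep.
\item[(ii)] On the tuples from some large set, $\phi$ is identically zero, or $M$-steep, or satisfies $|\phi-\gamma|\leq|\gamma|/10$ for a constant $\gamma\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both statements are clear for a constant function. By Lemma \ref{lem:lead} we may therefore assume that $t_j<t'_j$ implies $\phi(T)<\phi(T')$. For each index $t$ other than the first $q$ and the last $q$, let $y_t$ be the value of $\phi$ at some tuple with $t_j=t$. The sequence $(y_t)$ is increasing. If $t^-<t<t^+$, then all values of $\phi$ at tuples with $t_j=t$ lie between $y_{t^-}$ and $y_{t^+}$. It is thus enough to find a long subsequence of $(y_t)$ with the required behavior, and then to keep every third of its inner indices.

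For (i), color a triple of terms $y<y'<y''$ according to whether $y'$ is closer to $y$ or to $y''$, breaking ties arbitrarily. Take a long homogeneous subsequence, and let $c$ be its first term in the first case and its last term in the second. The distances from $c$ to the other terms are monotone and change by a factor of at least $2$ at each step. Thinning out raises this factor to $M$.

For (ii), keep terms of one sign and classify them by $\lfloor\log_{1.1}|y_t|\rfloor$. Either one class contains many terms, or many classes occur. In the second case we thin out as before.
\end{proof}

\subsection{Interpolation}

\begin{proof}[Proof of Lemma \ref{lem:steep}]
We may assume that $M\geq4D^2$, and we use induction on the number of functions. Suppose that, on a large set $I$, an $M$-steep system $f_1,\dots,f_r$ with $r<D$ spans all the given functions except one, which we call $\phi$. If $r=0$, it suffices to make the sign of $\phi$ constant by Ramsey's theorem. Otherwise take the tree from Lemma \ref{lem:tree}.

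Let $Z\subset I$ have $qr$ elements. Split it into $q$ successive groups of size $r$, and let $T_a$ consist of the $a$th element of every group. For a node with label $j$ that lies between the leaves $l$ and $l+1$, put the threshold between the elements $l$ and $l+1$ of the $j$th group. Then $T_a$ arrives at the leaf $a$. Let $w$ be the vector from \eqref{eq:window}. The matrix
\[\Big(\frac{f_a(T_b)}{w_a\,\|T_b\|_w}\Big)_{b,a}\]
has ones on the diagonal, and its other entries lie between $0$ and $\eps\leq1/(2r)$. It is therefore invertible, and its inverse has norm at most $2$ with respect to the maximum norm.

So for every function $g$ there are unique numbers $c_a^Z(g)$, linear in $g$, such that $g=\sum_ac^Z_a(g)f_a$ at the tuples $T_1,\dots,T_r$. They satisfy $|c_a^Z(g)|\,w_a\leq2\max_b|g(T_b)|/\|T_b\|_w$. Since $\|T_b\|_w\geq f_a(T_b)/w_a$, we obtain
\begin{equation}\label{eq:stable}
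|c_a^Z(g)|\leq2\max_b\frac{|g(T_b)|}{f_a(T_b)}.
\end{equation}

For each $a$, the map $Z\mapsto c^Z_a(\phi)$ is a function on $qr$-tuples. By Lemma \ref{lem:single}(i) we may pass to a large subset and find constants $c_a$ such that each function $Z\mapsto c_a^Z(\phi)-c_a$ is identically zero or $2$-steep. Put
\[g=\phi-\sum_{a=1}^rc_af_a,\qquad\text{so that}\qquad c_a^Z(g)=c^Z_a(\phi)-c_a.\]
Now pass to a large subset on which every ratio $g/f_a$ satisfies one of the three alternatives of Lemma \ref{lem:single}(ii).

The third alternative cannot occur. Indeed, if $|g/f_a-\gamma|\leq|\gamma|/10$ with $\gamma\neq0$, then \eqref{eq:stable} applied to $g-\gamma f_a$ gives $|c_a^Z(g)-\gamma|\leq|\gamma|/5$ for every $Z$. So $c_a^Z(g)$ is never zero and varies by a factor of at most $3/2$. It is then neither identically zero nor $2$-steep.

Hence either $g$ is identically zero, and $\phi$ already lies in the span of $f_1,\dots,f_r$, or all the ratios $g/f_a$ are $M$-steep. In the second case $g$ has constant sign, and $f_1,\dots,f_r,|g|$ is the required system.
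\end{proof}

\end{document}
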